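# Branching Random Walks, Decorated Poisson Processes and Gaussian Measures on Banach Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the predictions of Brunet and Derrida for branching random walks on a regular tree whose displacements follow an arbitrary centred Gaussian law on an arbitrary separable Banach space. The largest norm in generation $n$ is tight around its median, and every weak limit of the extremal process is a randomly shifted decorated Poisson point process. Seen from the leading particle, the extremal process converges to a limit that depends neither on the space nor on the Gaussian law. We locate the median up to $o(\log n)$ and find Bramson's coefficient $3/2$ in every Banach space. For non-Gaussian displacements, we characterise the laws for which the maxima of all Lipschitz path functionals have uniformly bounded fluctuations. This also gives fluctuation bounds for arbitrary heavy tails.

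## 1. Introduction

Start with one particle at the origin of a normed space. In each generation, every particle is replaced by $m\ge 2$ children, displaced from their parent by independent copies of a random vector $X$. We study the particles of generation $n$ that are farthest from the origin.

Brunet and Derrida [10] predicted that the extremes of such systems form a decorated Poisson point process, which is stable under superposition. On the real line with light tails, the maximum was analysed by Bramson [8], Addario-Berry and Reed [1] and Aïdékon [2]. The prediction was proved in [3, 4] for branching Brownian motion and by Madaule [19] for branching random walks. For regularly varying displacements, the maximum was found by Durrett [11], and Bhattacharya, Hazra and Roy [6] proved the multiplicative form of the prediction, allowing dependence between siblings.

Much less is known in higher dimensions. For branching Brownian motion in Euclidean $\mathbb R^d$, Mallein [20] proved tightness, Kim, Lubetzky and Zeitouni [16] proved convergence of the maximum, and Berestycki et al. [5] obtained the extremal process. For radially symmetric branching random walks in $\mathbb R^d$, Bezborodov and Gantert [7] located the maximum up to a tight error. These works use rotational symmetry and the compactness of the unit sphere.

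The purpose of this article is to dispense with symmetry, smoothness of the norm and finite dimension together. In this generality the second-order term of the maximum can grow like a power of $n$ (Example 7.2). Our proof of the limit theorem therefore uses no expansion of the centring, which is computed separately afterwards.

Section 2 contains the background and the main results, and Section 3 proves two inequalities used throughout. The three theorems are proved in Sections 4, 5 and 6, and their consequences are collected in Section 7.

## 2. Preliminaries and Main Results

### 2.1. Gaussian Measures

Let $X$ be a non-zero centred Gaussian vector in a separable Banach space $\mathbb B$. Replacing $\mathbb B$ by a closed subspace, we assume that $X$ has full support. Let $K$ be the unit ball of $\mathbb B^*$, and put
$$|f|=(\mathbf E f(X)^2)^{1/2},\qquad \mu=\mathbf E\|X\|.$$
By dominated convergence, $|\cdot|$ is weak\* continuous on the compact metrisable set $K$. We rescale so that $\max_K|f|=1$. For $x\in\mathbb B$, choose measurably a functional $f_x\in K$ of norm one with $f_x(x)=\|x\|$.

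Let $\Phi$ be the standard normal distribution function and $\bar\Phi=1-\Phi$. Define $\tau$ by
$$\mathbf P(\|X\|\le\tau(z))=\Phi(z).$$
We use the following facts, which can be found in [17].

**(G1)** If $K'\subset K$ and $\sup_{K'}|f|\le\rho$, then $\mathbf P(\sup_{K'}f(X)>\mu+t)\le e^{-t^2/2\rho^2}$ for $t\ge0$. Also $\mathbf Ee^{\beta\|X\|}\le e^{\beta\mu+\beta^2/2}$ for $\beta\geq 0$.

**(G2)** The function $\tau$ is increasing, $1$-Lipschitz and convex, and $\tau(z)-z\to0$ as $z\to\infty$. The last three properties come from Gaussian isoperimetry, Ehrhard's inequality and a theorem of Talagrand [24], respectively.

### 2.2. Decorated Poisson Point Processes

Put $\theta=\sqrt{2\log m}$. Point processes live on $(-\infty,\infty]$, with the vague topology, and $N(g)=\int g\,dN$. Let $\mathcal D$ be a point process whose largest atom is $0$. Let $\sum_i\delta_{p_i}$ be a Poisson process of intensity $\theta e^{-\theta s}ds$, and let $\mathcal D_i$ be independent copies of $\mathcal D$. The *decorated Poisson point process* $N_*=\sum_i\sum_{d\in\mathcal D_i}\delta_{p_i+d}$ satisfies
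$$\mathbf Ee^{-N_*(g)}=e^{-C_{\mathcal D}(g)},\qquad C_{\mathcal D}(g)=\int\theta e^{-\theta s}\big(1-\mathbf Ee^{-\mathcal D(g(s+\cdot))}\big)ds. \tag{2.1}$$
Shifting $N_*$ by $\theta^{-1}\log Z$, with $Z>0$ independent of $N_*$, gives the Laplace functional $\mathbf Ee^{-ZC_{\mathcal D}(g)}$. The image of $N_*$ under $x\mapsto e^x$ is a strictly $\theta$-stable point process. The image of the shifted process is a randomly scaled scale-decorated Poisson point process in the sense of [6].

### 2.3. Branching Random Walks

Attach independent copies $X_v$ of $X$ to the non-root vertices of the $m$-ary tree, and let $S_v$ be their sum along the path from the root to $v$. We write $(S_k)$ for the walk along one fixed ray, and $\mathcal F_n$ for the $\sigma$-field of the first $n$ generations. Put
$$M_n=\max_{|v|=n}\|S_v\|,\qquad a_n=\operatorname{med}M_n,\qquad N_n=\sum_{|v|=n}\delta_{\|S_v\|-a_n}.$$

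**Theorem 2.1.** *There is a decorated Poisson point process $N_*$, depending only on $m$, such that the following hold for every $\mathbb B$ and $X$ as above.*

1. *The sequence $(M_n-a_n)$ is tight.*
2. *If $M_n-a_n$ converges in law along a subsequence, its limit has distribution function $\mathbf E\exp(-Ze^{-\theta s})$ for a random variable $0<Z<\infty$. Along the same subsequence, $N_n$ converges weakly to $N_*$ shifted by $\theta^{-1}\log Z$, with $Z$ independent of $N_*$.*
3. *Along the full sequence, $\sum_{|v|=n}\delta_{\|S_v\|-M_n}$ converges weakly to $N_*$ seen from its largest atom.*

The proof applies unchanged to the real walk with $x$ in place of $\|x\|$. Hence the limit in part 3 is the one-dimensional limit of [19].

**Theorem 2.2.** *Let $b_n=\sqrt n\,\tau(\theta\sqrt n)$. For every $\mathbb B$ and $X$ as above,*
$$a_n=b_n-\frac{3}{2\theta}\log n+o(\log n).$$

### 2.4. Non-Gaussian Displacements

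Now let the labels $X_v$ be i.i.d. with any law $P$ on a separable metric space $(E,d)$. Write $A^r=\{x:d(x,A)<r\}$. We say that $P$ *expands at scale $r$* if
$$P(A^r)\ge\tfrac32P(A)\quad\text{for every Borel set $A$ with }P(A)\le\tfrac12 .$$
Let $\mathrm{Lip}_n$ be the class of functions $F:E^n\to\mathbb R$ that are $1$-Lipschitz in each coordinate. If $v_1,\dots,v_n$ is the path to $v$, put $M^F=\max_{|v|=n}F(X_{v_1},\dots,X_{v_n})$.

**Theorem 2.3.** *There is $c>0$, depending only on $m$, with the following properties.*

1. *If $P$ expands at scale $r$, then for all $n$, all $F\in\mathrm{Lip}_n$ and all $t\geq0$,*
$$\mathbf P(|M^F-\operatorname{med}M^F|>t)\le2e^{-ct/r}.$$
2. *If $\mathbf E|M^F-\operatorname{med}M^F|\le\rho$ for all $n$ and all $F\in\mathrm{Lip}_n$, then $P$ expands at every scale $r>\rho/c$.*

For sums of real displacements, tightness was proved by Bramson and Zeitouni [9] under a one-sided tail condition of this type, and extended by Fang [13].

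### 2.5. Discussions

The proof of Theorem 2.1 conditions on all but the last $k$ generations. Near an extremal particle every norm is almost linear, so the remaining subtrees are almost one-dimensional. We then show that no single subtree is likely to reach the top, and that those which do reach it move at speed $\theta+o(1)$. The first fact produces the Poisson structure, and the second fixes its exponent and decoration.

We do not claim that the law of $Z$ is independent of the subsequence. Part 3 of the theorem is unaffected, since the shift cancels there. The regular tree and the Gaussian law enter Theorems 2.1 and 2.2 in an essential way, through log-concavity.

## 3. Two Comparison Inequalities

Let $M_k^\circ$ be the maximum of the real branching random walk with standard normal steps, and $a_k^\circ$ its median. It is known [1, 21] that $M_k^\circ-a_k^\circ$ is tight, that $a_k^\circ=\theta k-\frac3{2\theta}\log k+O(1)$, and that for every $0<\gamma<\theta$,
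$$\mathbf P(M_k^\circ>a_k^\circ+y)\le C_\gamma e^{-\gamma y}\quad(y\in\mathbb R),\qquad \mathbf P(M_k^\circ>a_k^\circ+y)\ge c_0e^{-\theta y}\quad(0\le y\le\sqrt k). \tag{3.1}$$
For $y>\sqrt k$ the upper bound is just the union bound.

### 3.1. Comparison with Dimension One

The next proof combines the steepness method of Kolmogorov, Petrovskii and Piskunov with the martingale form of the Bakry–Ledoux proof of Gaussian isoperimetry.

**Proposition 3.1.** *There is a non-decreasing $1$-Lipschitz map $T_n$ with $M_n\overset d=T_n(M_n^\circ)$. In particular, $M_n-a_n$ is tight, and*
$$\mathbf P(M_n>a_n+y)\le C_\gamma e^{-\gamma y}\qquad(0<\gamma<\theta,\ y\in\mathbb R). \tag{3.2}$$

*Proof.* By the Arzelà–Ascoli theorem, the relation between laws asserted here is preserved under weak limits. Expand $X=\sum_iG_ie_i$, where the $G_i$ are independent standard normals and $\sum_if(e_i)^2=|f|^2$. The function $F(x)=\|\sum_{i\le d}x_ie_i\|$ is $1$-Lipschitz on Euclidean $\mathbb R^d$. It therefore suffices to treat standard normal steps in $\mathbb R^d$ and a $1$-Lipschitz $F$. We may also add independent $N(0,\varepsilon^2)$ variables to the values at the leaves, in both walks.

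Let $P_s$ be the heat semigroup, acting on $x$, and $\varphi_s$ the $N(0,s)$ density. Define
$$U_0(x,t)=\Phi\Big(\frac{t-F(x)}\varepsilon\Big),\quad U_{k+1}=(P_1U_k)^m,\qquad H_0(t)=\Phi(t/\varepsilon),\quad H_{k+1}=(H_k*\varphi_1)^m.$$
The two maxima have distribution functions $U_n(0,\cdot)$ and $H_n$. Each $H_k$ has a smooth, positive, bounded, log-concave density, since convolution and taking powers preserve these properties. Put $I_H=H'\circ H^{-1}$. We show by induction that
$$\partial_tU_k\ge I_{H_k}(U_k). \tag{3.3}$$
For $k=n$, this says that the monotone map from $H_n$ to $U_n(0,\cdot)$ is $1$-Lipschitz.

There is equality in (3.3) for $k=0$. The inequality is preserved by $(U,H)\mapsto(U^m,H^m)$, because $I_{H^m}(p^m)=mp^{m-1}I_H(p)$. It remains to treat the heat flow.

Fix $t$, and put $u(s,x)=P_sU_k(x,t)$, $w(s,x)=P_s\partial_tU_k(x,t)$ and $I_s=I_{H_k*\varphi_s}$. The recursion preserves the inequality $U_k(x+z,t+|z|)\ge U_k(x,t)$, so $|\nabla u|\le w$ for $s>0$. Log-concavity and direct differentiation give
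$$I_s''\le0,\qquad \partial_sI_s=\tfrac12I_s^2I_s''.$$
Let $W$ be a Brownian motion started at $x$. Then $u_r=u(1-r,W_r)$ and $w_r=w(1-r,W_r)$ are bounded continuous martingales on $[0,1]$.

Suppose that $w_0<I_1(u_0)$, and let $\sigma=\inf\{r:w_r\ge I_{1-r}(u_r)\}$. By the induction hypothesis, $\sigma\le1$. Before $\sigma$ we have $|\nabla u|\le w_r<I_{1-r}(u_r)$, so the drift of the bounded process $I_{1-r}(u_r)$ is
$$\tfrac12I_{1-r}''(u_r)\big(|\nabla u|^2-I_{1-r}(u_r)^2\big)\ge0 .$$
Thus $I_1(u_0)\le\mathbf EI_{1-\sigma}(u_\sigma)\le\mathbf Ew_\sigma=w_0$, a contradiction. ∎

### 3.2. Comparison with the First Moment

The next proof uses Lyons's conductance bound [18] and the chain-rule argument behind Shearer's inequality. It also uses averaging over cyclic shifts, which McDiarmid [22] applied to branching random walks.

**Proposition 3.2.** *Let the labels be i.i.d. with any law $P$ on a measurable space $E$. Let $A\subset E^n$ be measurable and invariant under cyclic shifts, and put $\Lambda=m^nP^n(A)$. Then*
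$$\mathbf P\big((X_{v_1},\dots,X_{v_n})\in A\text{ for some }|v|=n\big)\ge\frac{\log(1+\Lambda)}{mn}.$$

*Proof.* Assume $\Lambda>0$. Let $\mathbf E$ denote integration under $P^n$, and let $\nu=P^n(\cdot\mid A)$.

*Weights.* For $s\in\mathbb Z/n\mathbb Z$, reveal the coordinates in the order $s+1,\dots,s+n$. Let $\rho_{s,j}(x)$ be the factor by which the conditional probability of $A$ is multiplied when $x_j$ is revealed. Set $\rho_{s,j}=1$ if that probability is already zero. Then $\rho_{s,j}$ depends only on $x_j$ and the coordinates revealed earlier, and is a probability density in $x_j$. Integrating in reverse order of revelation shows that $\prod_{j>k}\rho_{s,j}$ has integral $1$ in $(x_{k+1},\dots,x_n)$.

Put $w_j=\prod_s\rho_{s,j}^{1/n}$. By the arithmetic–geometric mean inequality, $\prod_{j>k}w_j$ has integral at most $1$ in $(x_{k+1},\dots,x_n)$. Also $\prod_jw_j=1/P^n(A)$ almost everywhere on $A$. Hence $y_k=m^{-k}w_1\cdots w_k$ satisfies $y_n=1/\Lambda$ under $\nu$, and
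$$\mathbf E_\nu[G/y_k]\le m^k\,\mathbf EG\qquad\text{for every }G=G(x_1,\dots,x_k)\ge0. \tag{3.4}$$

*Conductances.* Put $b=m-1$ and $c_n=\mathbb 1_A$, and define
$$c_{k-1}=\mathbf E\Big[\frac{mc_k}{1+bc_k}\,\Big|\,x_1,\dots,x_{k-1}\Big].$$
We have $1-(1-p)^m\ge mp/(1+bp)$, and the right side is increasing and concave. By backward induction, the probability in the statement is at least $c_0$.

Let $\pi_0=1$ and $\pi_k=\pi_{k-1}/(1+bc_k)$. Then
$$\frac{\pi_{k-1}^2c_k}{1+bc_k}=\frac{(\pi_{k-1}-\pi_k)^2}b+\pi_k^2c_k.$$
Iterating this identity, and then using (3.4) and the Cauchy–Schwarz inequality, we obtain
$$c_0=\sum_{k=1}^n\frac{m^k}b\mathbf E(\pi_{k-1}-\pi_k)^2+\Lambda\mathbf E_\nu\pi_n^2\ \ge\ \mathbf E_\nu\frac1{b\sum_{k=1}^ny_k+y_n}\ \ge\ \frac1m\mathbf E_\nu\frac1{\sum_{k=1}^ny_k}.$$

*Rotations.* A cyclic shift of $x$ preserves $\nu$ and shifts the weights $w_j$ cyclically. Let $t_s=\sum_{k=s+1}^ny_k$. The shift by $s\in\{1,\dots,n\}$ turns $1/\sum_ky_k$ into
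$$\frac{y_s}{t_s+(t_0-t_s)/\Lambda}\ \ge\ \frac{t_{s-1}-t_s}{t_s+t_0/\Lambda}\ \ge\ \log\frac{t_{s-1}+t_0/\Lambda}{t_s+t_0/\Lambda}.$$
The last terms sum over $s$ to $\log(1+\Lambda)$. ∎

## 4. Computation of the Weak Limit of $N_n$

Part 1 of Theorem 2.1 is contained in Proposition 3.1. For $|v|=n$, write
$$d_v=a_n-\|S_v\|,\qquad f_v=f_{S_v},\qquad \hat f_v=f_v/|f_v|.$$
Given $\mathcal F_n$, applying $\hat f_v$ to the displacements below $v$ gives independent standard real branching random walks, one for each $v$.

Decompose the tree at generation $k$, and use the triangle inequality, (3.2) and (G1). This gives
$$\mathbf P(M_{n+k}>a_n+y)\le C_\gamma\exp\{(\theta^2+\gamma^2)k/2+\gamma\mu\sqrt k-\gamma y\}.$$
Taking $\gamma$ close to $\theta$, we find for each $\eta>0$ constants $c,C>0$ such that
$$\mathbf P\big(M_{n+k}>a_n+(\theta+\eta)k\big)\le Ce^{-ck}\qquad(n\ge0,\ k\ge1). \tag{4.1}$$
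Projecting by an $f\in K$ with $|f|=1$ shows that $a_n\ge a_n^\circ$. Hence $a_n/n\to\theta$.

### 4.1. Linearisation of the Norm

**Lemma 4.1.** *For each $\varepsilon\in(0,1)$ there is $\eta>0$ such that the following holds with probability tending to one. For all $|v|=n$ and all $f,g\in K$ with $f(S_v),g(S_v)\ge(\theta-\eta)n$, we have $|f|\ge1-\varepsilon$ and $|f-g|\le\varepsilon$.*

*Proof.* Put $\rho=\sqrt{1-\varepsilon^2/4}$ and $\eta=(1-\rho)\theta/2$, so that $\theta-\eta>\rho\theta$. By (G1) and a union bound, with probability tending to one, no $h\in K$ with $|h|\le\rho$ satisfies $h(S_v)\ge(\theta-\eta)n$ for any $|v|=n$. On this event $|f|>\rho$ and $|f+g|>2\rho$. The parallelogram law gives $|f-g|^2\le4-4\rho^2=\varepsilon^2$. ∎

**Lemma 4.2.** *For every $\beta>\theta$, the sequence $\sum_{|v|=n}e^{-\beta d_v}$ is tight.*

*Proof.* Fix $\beta'\in(\theta,\beta)$. Choose a large integer $\ell$, and then small $\eta,\varepsilon>0$, so that
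$$s=\frac{\theta+\eta+1/\ell}{1-\varepsilon}\quad\text{satisfies}\quad\frac{\ell(s^2-\theta^2)}2<\beta'.$$
By Proposition 3.2, $\mathbf P(M^\circ_{\ell y}>s\ell y)\ge e^{-\beta'y}$ for all large integers $y$. By Lemma 4.1, there are $\eta_0>0$ and events $\mathcal G_n\in\mathcal F_n$, of probability tending to one, on which $|f_v|\ge1-\varepsilon$ whenever $d_v\le\eta_0n$.

Let $y\le\eta_0n$ be a large integer and $k=\ell y$. On $\mathcal G_n$, each $v$ with $d_v\le y$ has conditional probability at least $e^{-\beta'y}$ of having a descendant in generation $n+k$ with norm above $a_n+(\theta+\eta)k$. These events are conditionally independent. Hence (4.1) gives
$$(1-e^{-1})\,\mathbf P\big(\mathcal G_n,\ \#\{v:d_v\le y\}>e^{\beta'y}\big)\le Ce^{-c\ell y}.$$
The right side is summable in $y$. Together with the tightness of $M_n-a_n$, this shows that the sum over $d_v\le\eta_0n/2$ is tight. By (G1), the remaining sum has expectation at most
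$$e^{-(\beta-\theta)\eta_0n/2}\,m^n\,\mathbf Ee^{\theta(\|S_n\|-a_n)}\le e^{-(\beta-\theta)\eta_0n/2+o(n)}.\qquad∎$$

**Lemma 4.3.** *Fix $D,t>0$. Let $(V_v)_{|v|=n}$ be independent of $\mathcal F_n$, with each $V_v$ distributed as $\sqrt tX$. Then*
$$\max_{v:\,d_v\le D}\big|\,\|S_v+V_v\|-\|S_v\|-\hat f_v(V_v)\big|\to0\quad\text{in probability}.$$

*Proof.* Put $\omega_\varepsilon(y)=\sup\{h(y):h\in2K,\ |h|\le\varepsilon\}$. Any weak\* limit of a sequence in $2K$ with $|h|\to0$ vanishes on the support of $X$, and is therefore zero. Thus $\omega_\varepsilon(y)\downarrow0$ as $\varepsilon\downarrow0$, for each $y$.

Work on the event of Lemma 4.1, with $n$ large, $d_v\le D$ and $\|y\|\le\eta n/4$. The functional $g=f_{S_v+y}$ satisfies $g(S_v)\ge\|S_v\|-2\|y\|\ge(\theta-\eta)n$. Therefore
$$0\le\|S_v+y\|-\|S_v\|-f_v(y)\le(g-f_v)(y)\le\omega_\varepsilon(y).$$
Moreover, $|f_v(y)-\hat f_v(y)|\le\varepsilon\|y\|/(1-\varepsilon)$. The number of $v$ with $d_v\le D$ is tight by Lemma 4.2. Take a conditional union bound, let $n\to\infty$, and then let $\varepsilon\to0$. ∎

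### 4.2. The Ancestors of the Extremal Particles

The next proof uses Ornstein–Uhlenbeck resampling, an idea taken from Biskup and Louidor [25].

**Lemma 4.4.** $\displaystyle\lim_{k\to\infty}\liminf_{n\to\infty}\,(a_{n+k}-a_n-a_k^\circ)=\infty$.

*Proof.* Choose $L$ with $\mathbf P(|M_n-a_n|\le L)\ge0.9$ for all $n$, and fix $t>0$. Let $S'$ be an independent copy of $S$, and put
$$\tilde S=\sqrt{1-t/n}\,S+\sqrt{t/n}\,S',\qquad\tilde d_v=a_n-\|\tilde S_v\|.$$
The pair $(S,\tilde S)$ is exchangeable. By Lemma 4.3 and $a_n/n\to\theta$, for each fixed $D$ and uniformly over $d_v\le D$,
$$\tilde d_v=d_v+\theta t/2-\sqrt t\,G_v+o_{\mathbf P}(1), \tag{4.2}$$
where each $G_v=\hat f_v(S'_v)/\sqrt n$ is standard normal given $S$.

Apply (4.2) to the leading particle. We obtain $D=D(t)\ge L$ such that, for large $n$ and with probability at least $0.8$, some $v$ has $d_v\le L$ and $\tilde d_v\le D$. By exchangeability, with probability at least $0.8$, some $v$ has $d_v\le D$ and $\tilde d_v\le L$.

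The density of $\sqrt tG_v-\theta t/2$ is at most $e^{-\theta x}/\sqrt{2\pi t}$. Put $\Sigma_n=\sum_{d_v\le D}e^{-\theta d_v}$. Then (4.2) and a conditional union bound give
$$0.8\le\mathbf E\min(1,c_1t^{-1/2}\Sigma_n)+o(1),\qquad c_1=\frac{e^{\theta(L+1)}}{\theta\sqrt{2\pi}}.$$
Consequently, with probability at least $0.6-o(1)$, we have both $\Sigma_n\ge\sqrt t/(10c_1)$ and $\min_vd_v\ge-L$.

Fix $A\ge L$ and $k\ge(A+D+1)^2$. By Lemma 4.1, $|f_v|\to1$ in probability, uniformly over $d_v\le D$. So, apart from an event of vanishing probability, a particle with $-L\le d_v\le D$ has a descendant in generation $n+k$ with norm above $a_n+a_k^\circ+A$ with conditional probability at least
$$\mathbf P(M_k^\circ>a_k^\circ+A+d_v+1)\ge c_0e^{-\theta(A+d_v+1)}.$$
It follows that
$$\liminf_n\mathbf P(M_{n+k}>a_n+a_k^\circ+A)\ge0.6\Big(1-\exp\Big\{-\frac{c_0e^{-\theta(A+1)}\sqrt t}{10c_1}\Big\}\Big).$$
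Given $A$, choose $t$ so that the right side exceeds $1/2$. Then $\liminf_n(a_{n+k}-a_n-a_k^\circ)\ge A$ for all large $k$. ∎

We write $\alpha_{n,k}\approx\alpha'_{n,k}$ if $\lim_k\limsup_n|\alpha_{n,k}-\alpha'_{n,k}|=0$. For $|u|=n-k$, let $x_u=a_n-\|S_u\|$. This is the distance that the descendants of $u$ must gain to reach $a_n$.

**Lemma 4.5.** *There are $A_k\to\infty$ and $\delta_k\to0$ with the following property. Let*
$$J_k=[a_k^\circ+A_k,\ (\theta+\delta_k)k],\qquad\mathcal W=\{|u|=n-k:\ x_u\in J_k\}.$$
*Then for each $L$,*
$$\mathbf P(\text{some }|v|=n\text{ with }d_v\le L\text{ has no ancestor in }\mathcal W)\approx0.$$

*Proof.* We have $\min_ux_u=a_n-M_{n-k}$. By Lemma 4.4 and tightness, $\mathbf P(\min_ux_u<a_k^\circ+A_k)\approx0$ if $A_k$ grows slowly enough.

Fix $\delta>0$, and put $\beta=\theta+\delta$ and $\beta'=\theta+\delta/4$. By (G1), the conditional probability that some $u$ with $x_u>\beta k$ has a descendant with $d_v\le L$ is at most
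$$e^{\beta L+(\theta^2+\beta^2)k/2+\beta\mu\sqrt k}\sum_{x_u>\beta k}e^{-\beta x_u}.$$
For these $u$ we have $e^{-\beta x_u}\le e^{-(\beta-\beta')\beta k}e^{-\beta'x_u}$. For large $k$ and then large $n$, Lemma 4.4 gives $x_u\ge a_k^\circ+d_u$. The displayed bound is therefore at most
$$e^{\beta L-\delta^2k/4+o(k)}\sum_{|u|=n-k}e^{-\beta'd_u}.$$
The last sum is tight by Lemma 4.2. A diagonal choice in $\delta$ and $L$ gives $\delta_k$. ∎

### 4.3. The One-Dimensional Cluster

Let $h_k$ be the density of $M_k^\circ$. It is smooth, positive and log-concave. Condition the real walk on $M_k^\circ=x$. For $r\le k$, let $\mathcal D^r_{k,x}$ record the positions, relative to $x$, of the $m^r$ particles that share the leader's ancestor $r$ generations back.

**Lemma 4.6.**

1. *For each $s$, $h_k(x+s)/h_k(x)\to e^{-\theta s}$ uniformly in $x\in J_k$. For large $k$, this ratio is at most $C_Le^{-\theta s/2}$ on $s\ge-L$.*
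2. *There are an infinite set $\mathcal K\subset\mathbb N$ and finite point processes $\delta_0=\mathcal D^0\le\mathcal D^1\le\cdots$ on $(-\infty,0]$ with the following property. For each $r$, $\mathcal D^r_{k,x_k}\Rightarrow\mathcal D^r$ along $k\in\mathcal K$ whenever $x_k/k\to\theta$.*

*Proof.* We follow the leader backwards, as in [3]. Let $Y_j$ be its displacement over the last $j$ steps, so that $Y_0=0$ and $Y_k=x$. Let $\mathcal B_j$ denote generation $j$ of a real branching random walk whose root has only $m-1$ children. Put $R_j(y)=\mathbf P(\max\mathcal B_j\le y)$, a smooth, positive, increasing, log-concave function. The conditional density of $(Y_1,\dots,Y_{k-1})$ is proportional to
$$\exp\Big\{-\frac12\sum_{j=1}^k(y_j-y_{j-1})^2\Big\}\prod_{j=1}^{k-1}R_j(y_j). \tag{4.3}$$
Given $Y$, the other particles lie at $\mathcal B_j-Y_j$ relative to the leader. Here the $\mathcal B_j$ are independent and conditioned on $\max\mathcal B_j\le Y_j$.

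*Part 1.* With $\Gamma$ a standard Gaussian bridge of length $k$,
$$h_k(x)=m^k\varphi_k(x)\,\mathbf E\prod_{j=1}^kR_j(jx/k+\Gamma_j).$$
The expectation increases with $x$. Hence the non-decreasing function $\lambda=-(\log h_k)'$ satisfies $\lambda(x)\le x/k$.

Choose $L_0$ so that $[a_k^\circ-L_0,a_k^\circ+L_0]$ has $h_k$-mass at least $1/2$ for all $k$. Let $x=a_k^\circ+y$ with $y>L_0$. Since $(\log h_k)'\ge-\lambda(x)$ on $(-\infty,x]$, translating this interval by $y-L_0$ gives
$$\tfrac12e^{-\lambda(x)(y-L_0)}\le\mathbf P(M_k^\circ\ge x-2L_0)\le C_\gamma e^{-\gamma(y-2L_0)}.$$
Thus $\lambda\to\theta$ uniformly within bounded distance of $J_k$. Together with the monotonicity of $\lambda$, this proves part 1.

*Part 2.* First take $x=\theta k$. List the relative positions in order of genealogical distance from the leader, and pad the list with $-\infty$. This gives a random element of the compact space $[-\infty,0]^{\mathbb N}$. Choose $\mathcal K$ along which it converges in law. Let $\mathcal D^r$ consist of the finite entries among the first $m^r$ entries of the limit.

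To change $x$, we couple Langevin dynamics, as Funaki and Spohn [14] do for convex gradient models. The potential in (4.3) is smooth and uniformly convex, so (4.3) is the limiting law of
$$dy_j=\big(y_{j+1}+y_{j-1}-2y_j+(\log R_j)'(y_j)\big)dt+\sqrt2\,dW_j .$$
Run two copies with the same noise and with endpoints $x<x'$. Their difference solves
$$\dot\Delta_j=\Delta_{j+1}+\Delta_{j-1}-(2+\kappa_j(t))\Delta_j,\qquad\kappa_j\ge0,\quad\Delta_0=0,\quad\Delta_k=x'-x.$$
By the maximum principle, the bounds $0\le\Delta_j\le j(x'-x)/k$ persist if they hold initially. So the two equilibrium laws can be coupled with these bounds. Comparing in the same way with the dynamics in which $R_j\equiv1$ shows that $Y_j$ stochastically dominates $jx/k+\Gamma_j$.

Hence, on replacing $\theta k$ by $x_k$, the variables $Y_1,\dots,Y_r$ change by $o(1)$, and their negative parts are tight. Let $g\ge0$ be bounded, continuous and zero near $-\infty$. Then
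$$\mathbf Ee^{-\mathcal D^r_{k,x}(g)}=e^{-g(0)}\,\mathbf E\prod_{j\le r}\Psi_j(Y_j),\qquad\Psi_j(y)=\mathbf E\big[e^{-\mathcal B_j(g(\cdot-y))}\,\big|\,\max\mathcal B_j\le y\big].$$
Each $\Psi_j$ is continuous, does not depend on $k$, and tends to $1$ at $+\infty$. It is therefore uniformly continuous on half-lines $[-c,\infty)$, and part 2 follows. ∎

Define $\mathcal D=\lim_r\mathcal D^r$, and let $N_*$ be the corresponding process (2.1). Its local finiteness is checked below.

### 4.4. Establishing the Weak Convergence: Proof of Theorem 2.1

For $u\in\mathcal W$ and each descendant $v$ of $u$ in generation $n$, define the *linearised position*
$$\hat f_u(S_v-S_u)-x_u.$$
For fixed large $k$, the depths $d_u$, $u\in\mathcal W$, are bounded above as $n\to\infty$, by Lemma 4.4. So $\#\mathcal W$ is tight by Lemma 4.2. By Lemma 4.3, the linearised positions differ from $\|S_v\|-a_n$ by $o_{\mathbf P}(1)$, uniformly. Given $\mathcal F_{n-k}$, they form independent real branching random walks, whose maxima have the bounded densities $h_k(x_u+\cdot)$. Put
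$$Z_{n,k}=\theta^{-1}\sum_{u\in\mathcal W}h_k(x_u).$$

*Step 1: the number of successful ancestors.* Let $Q_{n,k}(s)$ count the particles in generation $n-k$ that have a descendant in generation $n$ with norm above $a_n+s$. By Lemma 4.5, we may replace it by the number of $u\in\mathcal W$ whose linearised maximum exceeds $s$.

By Lemma 4.6, the conditional probability of this for a given $u$ is $(1+o(1))e^{-\theta s}h_k(x_u)/\theta$ as $k\to\infty$, uniformly in $u$. These probabilities tend to zero uniformly, because $A_k\to\infty$. Therefore
$$\mathbf Ez^{Q_{n,k}(s)}\approx\mathbf E\exp\{-(1-z)e^{-\theta s}Z_{n,k}\},\qquad0\le z<1. \tag{4.4}$$

From now on, $n$ runs along a subsequence on which $M_n-a_n\Rightarrow M$. Passing to a further subsequence, assume that $Z_{n,k}\Rightarrow Z_k$ in $[0,\infty]$ for every $k$. By (4.4) with $z=0$, every weak limit point $Z$ of $(Z_k)$ satisfies
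$$\mathbf P(M\le s)=\mathbf E\exp(-Ze^{-\theta s}).$$
This determines the law of $Z$ in terms of that of $M$. Hence $Z_k\Rightarrow Z$. Since $M$ is finite, $0<Z<\infty$.

*Step 2: clusters have bounded age.* For $r\le k$ we have $Q_{n,k}(s)\le Q_{n,r}(s)$. Thus, for every $j$,
$$\mathbf P(Q_{n,k}\ne Q_{n,r})\le\mathbf P(Q_{n,k}>j)+2^{j+1}\,\mathbf E\big[2^{-Q_{n,k}}-2^{-Q_{n,r}}\big].$$
By (4.4), both counts have the same finite mixed Poisson limit law. It follows that
$$\lim_{r\to\infty}\limsup_{k\to\infty}\limsup_{n\to\infty}\mathbf P\big(Q_{n,k}(s)\ne Q_{n,r}(s)\big)=0. \tag{4.5}$$

Let $g\ge0$ be Lipschitz, zero on $(-\infty,-L]$ and constant near $+\infty$. Let $N^r_{n,k}$ consist of the linearised positions of those particles that share an ancestor in generation $n-r$ with the linearised leader of their family.

If the two counts agree at $s=-L-1$, then all descendants of a given $u$ above $a_n-L-1$ have the same ancestor in generation $n-r$. Hence (4.5), Lemma 4.5 and the linearisation give
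$$\lim_{r\to\infty}\limsup_{k\to\infty}\limsup_{n\to\infty}\big|\mathbf Ee^{-N_n(g)}-\mathbf Ee^{-N^r_{n,k}(g)}\big|=0. \tag{4.6}$$

*Step 3: the Laplace functional.* We have $\mathbf E[e^{-N^r_{n,k}(g)}\mid\mathcal F_{n-k}]=\prod_{u\in\mathcal W}(1-p_u)$, where
$$p_u=\int_{-L}^\infty h_k(x_u+s)\Big(1-\mathbf Ee^{-\mathcal D^r_{k,x_u+s}(g(s+\cdot))}\Big)ds.$$
By Lemma 4.6 and dominated convergence, $p_u=(C_{\mathcal D^r}(g)+o(1))h_k(x_u)/\theta$ along $k\in\mathcal K$, uniformly in $u$. Also $\max_up_u\to0$. Letting $n\to\infty$ and then $k\to\infty$ in $\mathcal K$, we find that $\mathbf Ee^{-N^r_{n,k}(g)}$ tends to $\mathbf Ee^{-ZC_{\mathcal D^r}(g)}$. By (4.6) and monotone convergence,
$$\mathbf Ee^{-N_n(g)}\to\mathbf Ee^{-ZC_{\mathcal D}(g)}.$$

Since $N_n(g)$ is tight by Lemma 4.2, $C_{\mathcal D}(\varepsilon g)\to0$ as $\varepsilon\to0$. So $N_*$ is locally finite. The limit does not depend on the further subsequence chosen in Step 1, and part 2 follows.

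Recentring a non-zero point measure with no atom at $+\infty$ at its largest atom is a continuous operation, and it removes the shift. Thus every subsequence has a further subsequence along which the convergence in part 3 holds, always with the same limit. This proves part 3. ∎

## 5. Computation of the Centring: Proof of Theorem 2.2

### 5.1. The Lower Bound

Define $z_n$ by $\bar\Phi(z_n)=m^{-n}$, and put $q_n=\sqrt n\,\tau(z_n)$. Then $\sqrt n\,z_n=\theta n-\frac1{2\theta}\log n+O(1)$. Since $\tau$ is $1$-Lipschitz, $q_n\ge b_n-\frac1{2\theta}\log n-O(1)$.

The event $\{\|S_n\|>q_n\}$ is cyclically invariant and has probability $m^{-n}$. Proposition 3.2 and (3.2) give
$$\frac{\log2}{mn}\le\mathbf P(M_n>q_n)\le C_\gamma e^{-\gamma(q_n-a_n)}.$$
Thus $a_n\ge q_n-\gamma^{-1}\log n-O(1)$ for every $\gamma<\theta$, which is the required lower bound.

### 5.2. The Upper Bound

By (G2), the function $\zeta(z)=\tau(z)-z$ is convex and tends to zero. It is therefore non-negative and non-increasing, and its one-sided derivatives satisfy
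$$|\zeta'(z)|\le2\zeta(z/2)/z=o(1/z). \tag{5.1}$$
Fix $\varepsilon\in(0,1)$, put $\ell=2\theta^{-1}\log n$, and let
$$x_n=\sqrt n\,\tau\Big(\theta\sqrt n-\frac{(3/2-\varepsilon)\log n}{\theta\sqrt n}\Big)=b_n-\frac{3/2-\varepsilon}\theta\log n+o(1).$$
Then $m^n\mathbf P(\|S_n\|>x_n)\le Cn^{1-\varepsilon}$. It suffices to show that $\mathbf P(M_n>x_n)\to0$.

Since $\tau$ is $1$-Lipschitz,
$$\mathbf P(\|S_k\|>b_k+\ell)\le\bar\Phi(\theta\sqrt k+\ell/\sqrt k)\le m^{-k}n^{-2}.$$
So with probability tending to one, $\|S_u\|\le b_{|u|}+\ell$ for all $1\le|u|\le n$. By Lemma 4.1, we may also discard the leaves with $|f_v|<1/2$.

Consider one ray. Condition on $S_n$, and suppose that $\|S_n\|>x_n$ and that $f=f_{S_n}$ has $|f|\ge1/2$. The process $S_k-\frac knS_n$ is independent of $S_n$. Hence
$$f(S_k)=\tfrac kn\|S_n\|+|f|\,\Gamma_k,$$
where $\Gamma$ is conditionally a standard Gaussian bridge. Put $e_k=b_k-\theta k=\sqrt k\,\zeta(\theta\sqrt k)$. The barrier above forces
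$$|f|\,\Gamma_k\le e_k-\tfrac kne_n+2\ell\qquad(1\le k\le n).$$

For $k\le n/2$ we use $e_n\geq0$ and $e_k=o(\sqrt k)$. For $k=n-j\ge n/2$, (5.1) gives, uniformly in $j$,
$$e_k-\tfrac kne_n\le\sqrt n\big(\zeta(\theta\sqrt k)-\zeta(\theta\sqrt n)\big)+\tfrac jne_n=o(1)\,j/\sqrt n\le o(1)\sqrt j.$$
So for any fixed $\eta\in(0,1)$ and large $n$, the barrier forces
$$\Gamma_k\le\eta\sqrt{k\wedge(n-k)}+6\ell\qquad(0\le k\le n). \tag{5.2}$$

Let $N=\lfloor n/3\rfloor$. The pair $((\Gamma_k)_{k\le N},(\Gamma_{n-k})_{k\le N})$ has density at most $\sqrt3$ with respect to two independent standard Gaussian walks. For such a walk $W$, the classical ballot estimate gives $\mathbf P(\max_{k\le N}W_k\le6\ell)\le C\ell/\sqrt n$. The squared increments of $k\mapsto\eta\sqrt k$ sum to at most $\eta^2(1+\log n)$. The Cameron–Martin formula and Hölder's inequality, with exponents $1/(1-\eta)$ and $1/\eta$, therefore give
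$$\mathbf P\big(W_k\le\eta\sqrt k+6\ell\text{ for }k\le N\big)\le(C\ell/\sqrt n)^{1-\eta}(en)^{\eta/2}=n^{-1/2+\eta+o(1)}.$$
Thus (5.2) has probability at most $n^{-1+2\eta+o(1)}$, and
$$\mathbf P(M_n>x_n)\le o(1)+n^{2\eta-\varepsilon+o(1)}.$$
Taking $\eta<\varepsilon/2$ completes the proof. ∎

## 6. Non-Gaussian Displacements: Proof of Theorem 2.3

**Lemma 6.1.** *Suppose that $P$ expands at scale $r$. Let $u,w:E\to[0,1]$ be Borel functions with $w(y)\ge u(x)$ whenever $d(x,y)<r$. Then $\sqrt{\operatorname{Var}_Pu}\le10\|w-u\|_2$.*

*Proof.* Let $a$ be a median of $u$. For $s\ge a$, the $r$-neighbourhood of $\{u>s\}$ lies in $\{w>s\}$. For $s\le a$, the $r$-neighbourhood of $\{w<s\}$ lies in $\{u<s\}$. In both cases the set being enlarged has measure at most $1/2$. Integrating over $s$ gives
$$\|(w-a)_+\|_2^2\ge\tfrac32\|(u-a)_+\|_2^2,\qquad\|(a-u)_+\|_2^2\ge\tfrac32\|(a-w)_+\|_2^2.$$
By the triangle inequality, $\|(u-a)_+\|_2\le4.5\|w-u\|_2$ and $\|(a-u)_+\|_2\le5.5\|w-u\|_2$. ∎

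*Proof of part 1.* Put $\varepsilon=\min(1/800,m^{-2})$, and let
$$\Theta(s)=s+\varepsilon s(1-s),\qquad\chi(s)=1-(1-s)^m.$$
For $x\in E^k$, let $U_k(x,t)$ be the probability that the maximum of $F(x,\cdot)$ over a tree of depth $n-k$ exceeds $t$. We show by backward induction that
$$U_k(x,t-r)\ge\Theta(U_k(x,t)). \tag{6.1}$$
This is clear for $k=n$, where $U_n$ takes only the values $0$ and $1$.

For the induction step, put $u(y)=U_{k+1}((x,y),t)$ and $w(y)=U_{k+1}((x,y),t-r)$. Lemma 6.1 applies to this pair because $F\in\mathrm{Lip}_n$. By the induction hypothesis, $g=w-\Theta(u)$ takes values in $[0,1]$. With $s=\mathbf Eu$ and $\sigma^2=\operatorname{Var}u$, we get
$$\sigma\le10\big(\sqrt{\mathbf Eg}+\varepsilon s(1-s)+\varepsilon\sigma\big).$$
Hence $\sigma^2\le800\big(\mathbf Eg+\varepsilon^2s^2(1-s)^2\big)$, and so
$$\mathbf Ew=s+\varepsilon s(1-s)-\varepsilon\sigma^2+\mathbf Eg\ge s+(1-s)\eta,\qquad\text{where }\eta=\varepsilon s(1-\varepsilon s).$$
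Branching makes up for the factor $1-\varepsilon s$. Indeed,
$$\chi(\eta)\ge m\varepsilon s(1-\varepsilon s)^m\ge\varepsilon s(m-s)\ge\varepsilon\chi(s).$$
Therefore
$$1-\chi(\mathbf Ew)\le(1-\chi(s))(1-\chi(\eta))\le1-\Theta(\chi(s)).$$
Since $U_k(x,t)=\chi(s)$ and $U_k(x,t-r)=\chi(\mathbf Ew)$, this is (6.1).

Iterate (6.1) for $k=0$ on either side of a median. This gives $\mathbf P(|M^F-\operatorname{med}M^F|>jr)\le(1+\varepsilon/2)^{-j}$ for all integers $j\ge0$. ∎

*Proof of part 2.* Suppose that $0<p=P(A)\le1/2$ and $P(A^r)<3p/2$. Choose $n\geq1$ with $1\le m^np<m$, and take $F(x)=-d(x_n,A)$. Then
$$\mathbf P(M^F=0)\ge1-e^{-1},\qquad\mathbf P(M^F\le-r)\ge(1-3p/2)^{m^n}\ge e^{-3m}.$$
So the median is $0$, and $\rho\ge re^{-3m}$. ∎

## 7. Consequences of the Main Results

### 7.1. Explicit Corrections

**Corollary 7.1.** *In the Gaussian setting, suppose that $\mathbf P(\|X\|>t)=t^{\kappa+o(1)}e^{-t^2/2}$. Then*
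$$a_n=\theta n+\Big(\frac{\kappa-2}{2\theta}+o(1)\Big)\log n.$$

*Proof.* The hypothesis gives $\tau(z)=z+(\kappa+1+o(1))z^{-1}\log z$. Apply Theorem 2.2. ∎

In a Hilbert space, $\kappa=d-2$, where $d$ is the multiplicity of the top eigenvalue of the covariance [26]. The coefficient is then $(d-4)/2\theta$, in agreement with [7, 20].

Next take a stationary process in $C[0,1]$ whose correlation is $1-c|t|^\alpha+o(|t|^\alpha)$ near zero and less than one elsewhere. Pickands's theorem [23] gives $\kappa=2/\alpha-1$, so the coefficient is $(1/\alpha-3/2)/\theta$.

**Example 7.2.** The correction need not be logarithmic. Fix $\gamma>1/2$ and put $s_j=(\log j)^{-\gamma}$ for $j\ge3$. With independent standard normals $G_j$, let
$$X(j)=\sqrt{1-s_j^2}\,G_0+s_jG_j.$$
This is a Gaussian vector in the space of convergent sequences with the supremum norm. For distinct $i,j\le N$,
$$\mathbf P(X(i)>t,\ X(j)>t)\le\bar\Phi(t)e^{-t^2s_N^2/4}.$$
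Take $\log N\sim ct^{2/(2\gamma+1)}$ with $c$ small. Bonferroni's inequality gives $\mathbf P(\|X\|>t)\ge N\bar\Phi(t)/2$ for large $t$. Hence $\tau(z)-z\ge c'z^{2/(2\gamma+1)-1}$ for large $z$, and Theorem 2.2 yields
$$a_n-\theta n\ge c''n^{1/(2\gamma+1)}\qquad\text{for large }n.$$
The exponent can be arbitrarily close to $1/2$, whereas $a_n-\theta n=o(\sqrt n)$ always holds by (G2). Even in this example, the fluctuations are bounded and the limiting gaps are those of the real walk.

### 7.2. Displacements Satisfying a Poincaré Inequality

Suppose that $\operatorname{Var}_Pf\le C_P\,\mathbf E|\nabla f|^2$ for all bounded Lipschitz $f$. This covers all log-concave laws on $\mathbb R^d$. Such a law expands at scale $r=3\sqrt{C_P}$, by the argument of Gromov and Milman [15].

Indeed, take a $(2/r)$-Lipschitz function equal to $1$ on $A^{r/4}$ and to $0$ outside $A^{3r/4}$. If expansion failed for $A$, this function would give $P(A)/4\le2C_PP(A)/r^2$, which is false.

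**Corollary 7.3.** *Let the displacements have any law on a separable Banach space that expands at scale $r$. Put $\bar q_n=\inf\{x:m^n\mathbf P(\|S_n\|>x)\le1/3\}$. Then, with constants depending only on $m$,*
$$\mathbf P(|M_n-a_n|>t)\le2e^{-ct/r},\qquad\bar q_n-Cr\log(2n)\le a_n\le\bar q_n.$$

*Proof.* The tail bound is Theorem 2.3, and $a_n\le\bar q_n$ follows from the union bound. Proposition 3.2 gives $\mathbf P(M_n\ge\bar q_n)\ge\log(4/3)/(mn)$. Compare this with the tail bound. ∎

### 7.3. Arbitrary Heavy Tails

Every real displacement has the law of $\psi(\xi)$, where $\psi$ is non-decreasing and $\xi$ has density $e^{-|x|}/2$.

**Corollary 7.4.** *Let $t>0$ and $T=n\log m+t$. Let $\Delta>0$ be an upper bound for $\psi(x+1)-\psi(x)$ on $|x|\le T+1$. For every $F\in\mathrm{Lip}_n$ there is $a\in\mathbb R$ with*
$$\mathbf P(|M^F-a|>s\Delta)\le2e^{-cs/7}+2e^{-t}\qquad(s\ge0).$$

*Proof.* Clip each $\xi$ to $[-T,T]$. With probability at least $1-2e^{-t}$, this changes no label in the first $n$ generations. The law of $\xi$ has Poincaré constant $4$, so it expands at scale $6$. The law of the clipped displacement therefore expands at scale $7\Delta$. Apply Theorem 2.3. ∎

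For symmetric Pareto tails of index $\alpha$, the scale $\Delta$ is of order $m^{n/\alpha}$, as in [6, 11]. For symmetric tails $e^{-x^\kappa}$ with $\kappa<1$, it is of order $n^{1/\kappa-1}$, the scale appearing in [12]. For exponential tails it is bounded. In each case, the bound holds for every functional in $\mathrm{Lip}_n$, and not only for sums.

## Appendix. List of Notations

| Notation | Description | Section |
|---|---|---|
| $K$, $f_x$ | Dual unit ball, norming functional of $x$ | 2.1 |
| $\tau$ | Quantile function of the norm of $X$, in Gaussian coordinates | 2.1 |
| $\theta$ | $\sqrt{2\log m}$ | 2.2 |
| $N_*$, $\mathcal D$, $C_{\mathcal D}$ | Limit process, its decoration and its Laplace exponent | 2.2 |
| $M_n$, $a_n$, $N_n$ | Largest norm, its median, extremal process | 2.3 |
| $M_k^\circ$, $a_k^\circ$, $h_k$ | One-dimensional maximum, its median and its density | 3, 4.3 |
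| $d_v$, $x_u$ | Depth below the median, gain required of an ancestor | 4 |
| $J_k$, $\mathcal W$ | Window of relevant gains, and the ancestors in it | 4.2 |
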